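\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cons}[thm]{Construction}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\RB}{\mathbb{R}}
\newcommand{\CB}{\mathbb{C}}
\newcommand{\ZB}{\mathbb{Z}}
\newcommand{\TB}{\mathbb{T}}
\newcommand{\HB}{\mathbb{H}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dbar}{\bar{\partial}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The Godbillon-Vey class vanishes on amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a $C^{2}$ foliated circle bundle with amenable holonomy group has zero Godbillon-Vey class. Earlier vanishing theorems rule out resilient leaves, which amenable groups can have. Our method is instead to use conformal welding to construct a primitive of the Bott-Thurston cocycle which is bounded along orbits, and can therefore be averaged. In class $C^{2+\alpha}$ we obtain the stronger conclusion that the Godbillon-Vey class, although unbounded, is weakly bounded. In particular the centre of the Bott-Virasoro group is undistorted in every finitely generated subgroup.
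\end{abstract}

\section{Introduction}

The Godbillon-Vey class has been shown to vanish under a succession of dynamical hypotheses in \cite{herman,mmt,duminy,cc,hk,hl}. In this paper we show that, for a foliated circle bundle, it vanishes as soon as the holonomy group is amenable. The proof uses no structure theory for foliations or for groups of diffeomorphisms. It rests on the distortion theory of univalent functions.

Write $\Diff^{r}$ for the group of orientation preserving $C^{r}$ diffeomorphisms of the circle $\TB=\RB/\ZB$, regarded as a discrete group. A $C^{2}$ foliated circle bundle $E\rightarrow B$ has two basic characteristic classes. These are the Euler class, and the Godbillon-Vey class $GV\in H^{3}(E;\RB)$. The integral of $GV$ over the fibres is, up to sign, induced by a universal class $gv\in H^{2}(\Diff^{2};\RB)$, represented by the \emph{Bott-Thurston cocycle} \cite{bott1}
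\begin{equation}\label{bt}
c(g,h):=\int_{\TB}\log h'\;d(\log g'\circ h).
\end{equation}

The real Euler class vanishes on every amenable subgroup of $\Diff^{2}$. One can see this either from the existence of an invariant probability measure on the circle, following Hirsch and Thurston \cite{ht}, or from the boundedness of the class. Neither argument applies to $gv$. By the theorems of Thurston and Mather \cite{th1,th2}, there is a closed surface group acting on the circle, with support in a proper interval, on which $gv$ is nonzero. This action has invariant probability measures. Moreover, placing $k$ copies of it on disjoint intervals multiplies the Godbillon-Vey number by $k$ without changing the surface, so $gv$ is unbounded.

The known vanishing results go back to Herman \cite{herman}, who treated actions of $\ZB^{2}$. The strongest is Duminy's theorem \cite{duminy,cc} (see also \cite{hl}), according to which a foliation with $GV\neq0$ has a \emph{resilient} leaf. This disposes of groups of subexponential growth. However, resilient orbits already occur for the solvable group generated by $x\mapsto x+1$ and $x\mapsto2x$. Hurder and Katok \cite{hk} proved a vanishing theorem for secondary classes of amenable \emph{foliations}, but it necessarily excludes the Godbillon-Vey class, since the weak stable foliation of a hyperbolic surface is amenable and has $GV\neq0$. Finally, while solvable subgroups of $\Diff^{2}$ have been classified \cite{navas}, amenable ones have not. To our knowledge it has remained open whether $gv$ can be nonzero on an amenable group. We settle this question in the regularity in which the class is classically defined.

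\begin{thm}\label{mainintro}
The class $gv$ restricts to zero on every amenable subgroup of $\Diff^{2}$. Consequently, every $C^{2}$ foliated circle bundle $E\rightarrow B$ with amenable holonomy group has $GV=0$ in $H^{3}(E;\RB)$.
\end{thm}

The regularity cannot be lowered to allow jumps in the derivative (see Remark \ref{pl}).

Theorem \ref{mainintro} reflects a property of $gv$ on the whole diffeomorphism group. A class in degree 2 is \emph{weakly bounded} if it has a representative which is bounded in the second variable for each fixed value of the first \cite{nr,fs}. Weakly bounded classes which are not bounded were constructed in \cite{fs,am}. Recently Maruyama \cite{maruyama}, answering a question of Nariman, showed that the Euler classes of foliated sphere bundles, and the Pontryagin classes of smooth ones, are weakly bounded. His argument uses the fact that these classes vanish in the leafwise cohomology of the total space. We use instead the action of the diffeomorphism group on univalent functions.

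\begin{thm}\label{weakintro}
For every $0<\alpha\leq1$, the restriction of $gv$ to $\Diff^{2+\alpha}$ is weakly bounded.
\end{thm}

Here $\Diff^{2+\alpha}$ consists of the diffeomorphisms with $\alpha$-H\"older second derivative. Weakly bounded classes are hyperbolic in the sense of Gromov \cite[Proposition 2.12]{maruyama}. Thus for a $C^{2+\alpha}$ foliated circle bundle over a closed manifold, any form representing the fibre integral of $GV$ has a bounded primitive on the universal cover. We also obtain the following consequence for the \emph{Bott-Virasoro group}, which is the central extension of $\Diff^{2+\alpha}$ by $\RB$ defined by $c$.

\begin{cor}\label{virintro}
Every nonzero element of the central $\RB$ in the Bott-Virasoro group is undistorted in every finitely generated subgroup containing it.
\end{cor}

Section \ref{sc1} collects the background we need on the Godbillon-Vey class, weak boundedness and conformal welding. In Section \ref{sc2} we construct an explicit primitive of $c$ for smooth diffeomorphisms, and bound it using Bieberbach's inequality. This already proves both theorems in class $C^{\infty}$. The estimate involves three derivatives, and in Section \ref{sc3} we show that the primitive is stable enough under smoothing to give the theorems as stated.

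Let us indicate the origin of the analytic ideas. The link between welding and the Virasoro algebra goes back to Kirillov \cite{kirillov}. The function $\beta$ appearing in the proof of Proposition \ref{identity} is closely related to the universal Liouville action of Takhtajan and Teo \cite{tt}, and a representative of the Bott-Virasoro class defined through welding was given by Alekseev, Shatashvili and Takhtajan \cite{ast}. We therefore claim no originality for the algebraic identity in Proposition \ref{identity}. The principle that univalence bounds a primitive is due to McMullen \cite{mcmullen}, who used Nehari's inequality in this way to prove that the moduli space of Riemann surfaces is K\"ahler hyperbolic. What is new here is the uniform bound on the diffeomorphism group, its extension to low regularity, and the consequences above.

\section{Background}\label{sc1}

\subsection{The Godbillon-Vey class of a group of diffeomorphisms}

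We identify functions on $\TB$ with 1-periodic functions on $\RB$, and write $\|\cdot\|$ for the supremum norm. A diffeomorphism and a lift of it to $\RB$ are denoted by the same letter, and $gh$ means $g\circ h$. For $g\in\Diff^{2}$ put $u_{g}:=\log g'$, so that
\begin{equation}\label{chain}
u_{gh}=u_{g}\circ h+u_{h}.
\end{equation}
For $C^{1}$ functions $a,b:\TB\rightarrow\CB$ define
\[
A(a,b):=\int_{\TB}a\,db.
\]
The form $A$ is bilinear and antisymmetric, it vanishes if either argument is constant, and $A(a\circ f,b\circ f)=A(a,b)$ for all $f\in\Diff^{2}$. Equation \eqref{bt} reads $c(g,h)=A(u_{h},u_{g}\circ h)$. By \eqref{chain}, for any $f\in\Diff^{2}$ we have $c(g,h)=A(u_{hf}-u_{f},u_{ghf}-u_{hf})$, and therefore
\begin{equation}\label{homog}
c(g,h)=A(u_{f},u_{hf})+A(u_{hf},u_{ghf})-A(u_{f},u_{ghf}).
\end{equation}
The coboundary of a function $b$ on a group is $\delta b(g,h):=b(g)+b(h)-b(gh)$.

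Let $\Gamma\subset\Diff^{2}$ be a subgroup. It acts on the right, by pullback, on the space $\Omega^{0}$ of $C^{1}$ functions on $\TB$ and on the space $\Omega^{1}$ of continuous 1-forms. The double complex $C^{*}(\Gamma;\Omega^{*})$ computes the equivariant cohomology $H^{*}_{\Gamma}(\TB;\RB)$. Bott's formula \cite{bott2} (see also \cite{cm}) states that the Godbillon-Vey class of any foliated circle bundle with holonomy in $\Gamma$ is, up to sign, the pullback of the class of the cocycle
\[
\gamma\in C^{2}(\Gamma;\Omega^{1}),\hspace{7mm}\gamma(g,h):=u_{h}\,d(u_{g}\circ h).
\]
Its integral over $\TB$ is $c$. The following is a version of the transfer argument of \cite{ht}.

\begin{prop}\label{transfer}
Suppose that $\Gamma$ preserves a probability measure $\nu$ on $\TB$, and that $gv$ restricts to zero on $\Gamma$. Then every foliated circle bundle with holonomy in $\Gamma$ has $GV=0$.
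\end{prop}

\begin{proof}
Write $c=\delta b$ on $\Gamma$, and define $\theta\in C^{1}(\Gamma;\Omega^{1})$ by $\theta(g):=b(g)\,dx$. Every value of $\gamma-\delta\theta$ has integral zero. Hence $\gamma-\delta\theta=d\lambda$ for a unique $\lambda\in C^{2}(\Gamma;\Omega^{0})$ whose values have zero $\nu$-integral. Since $d\delta\lambda=\delta\gamma=0$, the values of $\delta\lambda$ are constant functions. By invariance of $\nu$ they have zero $\nu$-integral, so $\delta\lambda=0$. Thus $\gamma=\delta\theta+d\lambda$ is a coboundary in the total complex.
\end{proof}

\subsection{Weakly bounded classes}

\begin{defn}\label{primitive}
Let $\Gamma\subset\Diff^{2}$ be a subgroup. A \textbf{primitive} of $c$ on $\Gamma$ is a function $p:\Gamma\times\Gamma\rightarrow\RB$ such that
\begin{equation}\label{primeq}
c(g,h)=p(h,f)+p(g,hf)-p(gh,f),\hspace{7mm}f,g,h\in\Gamma.
\end{equation}
It is \textbf{bounded along orbits} if $\sup_{f\in\Gamma}|p(g,f)|<\infty$ for each $g\in\Gamma$.
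\end{defn}

The existence of a primitive which is bounded along orbits says that $gv$ maps to zero in $H^{2}(\Gamma;\ell^{\infty}(\Gamma))$. This is equivalent to weak boundedness \cite{fs}. We need only the following easy direction.

\begin{lemma}\label{weak}
Suppose that $c$ has a primitive on $\Gamma$ which is bounded along orbits. Then $gv$ is weakly bounded on $\Gamma$. Moreover, in the central extension of $\Gamma$ by $\RB$ defined by $c$, every nonzero element of $\RB$ is undistorted in every finitely generated subgroup containing it.
\end{lemma}

\begin{proof}
Put $b(g):=p(g,\id)$. Taking $f=\id$ in \eqref{primeq} shows that the cocycle $c_{1}:=c-\delta b$ is given by
\[
c_{1}(g,h)=p(g,h)-p(g,\id),
\]
which is bounded in $h$. Taking $g=\id$ in \eqref{primeq} gives $p(\id,\cdot)=0$, so $c_{1}$ is normalised. The extension is isomorphic to $\Gamma\times\RB$ with the product $(g,s)(h,t)=(gh,s+t+c_{1}(g,h))$. Left multiplication by a fixed element changes the second coordinate by a bounded amount. Hence the word length of $(\id,t)$ with respect to any finite set is at least a positive constant times $|t|$.
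\end{proof}

By \eqref{homog}, the function $A(u_{f},u_{gf})=A(u_{f},u_{g}\circ f)$ is a primitive of $c$. It is not bounded along orbits, because there is no control on $u_{f}$. Our aim is to replace $u_{f}$ by a function which is controlled independently of $f$.

\subsection{Conformal welding}

Let $f\in\Diff^{\infty}$. The conformal welding theorem \cite{kirillov} provides conformal maps $\Phi$ and $\Psi$, from the interior and exterior of the unit circle onto the two sides of a smooth Jordan curve, with
\[
\Phi(0)=0,\hspace{7mm}\Psi(\infty)=\infty,\hspace{7mm}\Psi(e^{2\pi ix})=\Phi(e^{2\pi if(x)}).
\]
Both maps are smooth, with nonvanishing derivative, up to the unit circle, and they are unique up to a common constant factor.

We work in the coordinate $z=x+iy$, where $w=e^{2\pi iz}$. Let $\HB$ and $\HB_{-}$ be the closed upper and lower half-planes, and define
\[
\phi_{f}(z):=\frac{1}{2\pi i}\log\Phi(w)\quad(z\in\HB),\hspace{7mm}\psi_{f}(z):=\frac{1}{2\pi i}\log\Psi(w)\quad(z\in\HB_{-}).
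\]
These maps are injective and commute with $z\mapsto z+1$. Their images cover $\CB$ and meet along a smooth curve. Given a lift of $f$, we choose the branches so that $\psi_{f}=\phi_{f}\circ f$ on $\RB$.

The derivative $\phi_{f}'=w\Phi'(w)/\Phi(w)$ is a nonvanishing holomorphic function of $w$ in the disc, equal to 1 at the origin. The analogous statement holds for $\psi_{f}'$ at $w=\infty$. We can therefore make the following definition.

\begin{defn}
The \textbf{welding functions} of $f$ are $L_{f}:=\log\phi_{f}'$ on $\HB$ and $K_{f}:=\log\psi_{f}'$ on $\HB_{-}$, with the branches chosen to tend to zero as $|y|\rightarrow\infty$.
\end{defn}

Both functions are 1-periodic, smooth up to $\RB$ and holomorphic in the interior. Differentiating the welding equation gives
\begin{equation}\label{weld}
K_{f}=L_{f}\circ f+u_{f}+\text{constant}\hspace{7mm}\text{on }\RB.
\end{equation}

Bieberbach's inequality $|a_{2}|\leq2$ says that a function $\phi$ which is univalent on the disc of radius $r$ about $z$ satisfies $|\phi''(z)/\phi'(z)|\leq4/r$. Hence
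\begin{equation}\label{koebe}
|L_{f}'(x+iy)|\leq\frac{4}{y}\hspace{7mm}\text{for all }f\in\Diff^{\infty}\text{ and }y>0.
\end{equation}
This is the control, independent of $f$, that we will use.

Finally we recall the theorem of Ahlfors and Bers \cite{ab}. If $\mu$ is a measurable function on $\CB$ with $\|\mu\|_{\infty}\leq1$, then for each $|t|<1$ there is a unique quasiconformal homeomorphism $W_{t}$ of $\CB$ which fixes $0$ and $1$ and has Beltrami coefficient $t\mu$. The map $(t,z)\mapsto W_{t}(z)$ is continuous, and is holomorphic in $t$. It is also holomorphic in $z$ on any open set where $\mu=0$.

\section{A bounded primitive for smooth diffeomorphisms}\label{sc2}

\begin{cons}\label{P}
For $f,g\in\Diff^{\infty}$ we define the complex number
\[
P(g,f):=A(L_{gf},u_{g^{-1}})-A(L_{f},u_{g})-A(L_{f},L_{gf}\circ g),
\]
in which the welding functions are restricted to $\RB$.
\end{cons}

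Note that $f$ enters this formula only through $L_{f}$ and $L_{gf}$.

\begin{prop}\label{identity}
For all $f,g,h\in\Diff^{\infty}$ we have
\[
c(g,h)=P(h,f)+P(g,hf)-P(gh,f).
\]
\end{prop}

\begin{proof}
Put $\ell_{f}:=L_{f}\circ f$ and $\beta(f):=A(\ell_{f},u_{f})$. We have $u_{gf}-u_{f}=u_{g}\circ f$ and $u_{g^{-1}}\circ g=-u_{g}$. Using the invariance of $A$ under reparametrisation, we can therefore rewrite $P$ as
\[
P(g,f)=-A(\ell_{f}+\ell_{gf},\,u_{gf}-u_{f})-A(\ell_{f},\ell_{gf}).
\]
Expanding, and using antisymmetry, gives
\[
P(g,f)=\beta(f)-\beta(gf)-\big[A(\ell_{f},\ell_{gf})+A(\ell_{f},u_{gf})+A(u_{f},\ell_{gf})\big].
\]
By \eqref{weld}, the expression in square brackets equals $A(K_{f},K_{gf})-A(u_{f},u_{gf})$. Now $K_{f}K_{gf}'$ is periodic and holomorphic in the lower half-plane, and it tends to zero as $y\rightarrow-\infty$. Cauchy's theorem then gives $A(K_{f},K_{gf})=0$. Thus
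\[
P(g,f)=A(u_{f},u_{gf})+\beta(f)-\beta(gf).
\]
The terms involving $\beta$ cancel in the alternating sum, and the result follows from \eqref{homog}.
\end{proof}

To estimate $P$ we convert it to an area integral, to which \eqref{koebe} applies. We will need to keep track of the dependence on $g$ at small scales.

\begin{defn}
Let $M\geq1$. We say that $g\in\Diff^{2}$ is \textbf{$M$-regular} if $M^{-1}\leq g'\leq M$ and $\|g''\|\leq M$. For a smooth periodic function $v$ and $0<\eps\leq1$, the \textbf{norm at scale $\eps$} of $v$ is
\[
|v|_{\eps}:=\eps^{-2}\|v\|+\eps^{-1}\|v'\|+\|v''\|+\eps\|v'''\|.
\]
\end{defn}

From now on, unless stated otherwise, $C$ denotes a constant which depends only on $M$ and may change from line to line. Expressions such as $|g-\id|_{\eps}$ refer to arbitrarily chosen lifts.

Fix a smooth function $\chi:[0,\infty)\rightarrow[0,1]$ which equals 1 on $[0,\frac{1}{2}]$ and 0 on $[1,\infty)$. Given $g\in\Diff^{\infty}$ and $0<\eps\leq1$, put $v:=g-\id$. We extend $g$ and $u_{g}$ to $\HB$ by the usual almost holomorphic formulae
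\begin{align*}
G(x+iy)&:=x+iy+\chi(y/\eps)\Big(v(x)+iyv'(x)-\tfrac{1}{2}y^{2}v''(x)\Big),\\
U_{g}(x+iy)&:=\chi(y/\eps)\big(u_{g}(x)+iyu_{g}'(x)\big).
\end{align*}

\begin{lemma}\label{extension}
Let $g\in\Diff^{\infty}$ be $M$-regular. Then $\operatorname{Im}G(x+iy)\geq y/M$. The functions $\dbar G$, $\dbar U_{g}$ and $\dbar U_{g^{-1}}$ vanish for $y\geq\eps$, and satisfy
\[
|\dbar G|\leq C\,\frac{y^{2}}{\eps}\,|v|_{\eps},\hspace{7mm}|\dbar U_{g}|+|\dbar U_{g^{-1}}|\leq C\,\frac{y}{\eps}\,|v|_{\eps}.
\]
Moreover, for every $f\in\Diff^{\infty}$,
\begin{equation}\label{area}
P(g,f)=2i\int_{0}^{\eps}\!\!\int_{0}^{1}\Big(L_{f}'\,\dbar U_{g}-L_{gf}'\,\dbar U_{g^{-1}}+L_{f}'\,(L_{gf}'\circ G)\,\dbar G\Big)\,dx\,dy.
\end{equation}
\end{lemma}

\begin{proof}
We have $\operatorname{Im}G=y\big((1-\chi)+\chi g'\big)\geq y/M$. With $\dbar=\frac{1}{2}(\partial_{x}+i\partial_{y})$, and with $\chi$ and $\chi'$ evaluated at $y/\eps$, we compute
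\begin{align*}
\dbar G&=-\tfrac{1}{4}\chi\,y^{2}v'''+\frac{i}{2\eps}\chi'\,\Big(v+iyv'-\tfrac{1}{2}y^{2}v''\Big),\\
\dbar U_{g}&=\tfrac{i}{2}\chi\,yu_{g}''+\frac{i}{2\eps}\chi'\,\big(u_{g}+iyu_{g}'\big).
\end{align*}
On the support of $\chi'$ we have $\eps/2\leq y\leq\eps$, and the bound on $\dbar G$ follows. Since $g$ is $M$-regular, the function $u=u_{g}$ satisfies
\[
\|u\|\leq C\|v'\|,\hspace{7mm}\|u'\|\leq C\|v''\|,\hspace{7mm}\|u''\|\leq C\big(\|v''\|+\|v'''\|\big).
\]
The same inequalities hold for $u=u_{g^{-1}}=-u_{g}\circ g^{-1}$, by the chain rule. This gives the bounds on $\dbar U_{g}$ and $\dbar U_{g^{-1}}$.

Now let $F$ be $L_{f}$ or $L_{gf}$, and let $V$ be a smooth periodic function on $\HB$ which is holomorphic for $y\geq\eps$ and has bounded derivative there. Apply Stokes' theorem to $F\,dV$ on $[0,1]\times[0,Y]$. The vertical sides cancel by periodicity, and the contribution of the top side tends to zero as $Y\rightarrow\infty$ because $F$ does. Since $dF\wedge dV=F'\,\dbar V\,dz\wedge d\bar{z}$, we obtain
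\[
A(F,V)=-2i\int_{0}^{\eps}\!\!\int_{0}^{1}F'\,\dbar V\,dx\,dy.
\]
We apply this with $V$ equal to $U_{g^{-1}}$, $U_{g}$ and $L_{gf}\circ G$. The last of these is defined because $G$ maps $\HB$ into itself. It restricts to $L_{gf}\circ g$ on $\RB$, and $\dbar(L_{gf}\circ G)=(L_{gf}'\circ G)\,\dbar G$. Substituting into Construction \ref{P} gives \eqref{area}.
\end{proof}

The vanishing of the $\dbar$-derivatives along $\RB$ exactly compensates for the growth allowed by \eqref{koebe}. This is our main estimate.

\begin{thm}\label{bound}
If $g\in\Diff^{\infty}$ is $M$-regular and $0<\eps\leq1$, then
\[
|P(g,f)|\leq C\,|g-\id|_{\eps}\hspace{7mm}\text{for all }f\in\Diff^{\infty}.
\]
In particular, the real part of $P$ is a primitive of $c$ on $\Diff^{\infty}$ which is bounded along orbits.
\end{thm}

\begin{proof}
By \eqref{koebe} and Lemma \ref{extension}, we have $|L_{f}'|\leq4/y$, $|L_{gf}'|\leq4/y$ and $|L_{gf}'\circ G|\leq4M/y$. Each of the three terms of the integrand in \eqref{area} is therefore bounded by $C\eps^{-1}|g-\id|_{\eps}$, and the domain of integration has area $\eps$. The final statement follows from Proposition \ref{identity}, since $c$ is real.
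\end{proof}

\section{The vanishing theorem in class $C^{2}$}\label{sc3}

We cannot apply Theorem \ref{bound} directly to a group of $C^{2}$ diffeomorphisms, and smoothing its elements destroys the relations between them. We will show that the resulting errors in \eqref{primeq} tend to zero uniformly in $f$. This requires us to control the dependence of $P$ on each of its arguments. We begin with the first.

\begin{lemma}\label{first}
Let $g,\tilde{g}\in\Diff^{\infty}$ be $M$-regular, and suppose that $\|g'''\|\leq M/\eps$, where $0<\eps\leq1$. Then
\[
|P(\tilde{g},f)-P(g,f)|\leq C\,|\tilde{g}-g|_{\eps}\hspace{7mm}\text{for all }f\in\Diff^{\infty}.
\]
\end{lemma}

\begin{proof}
The diffeomorphism $e:=\tilde{g}g^{-1}$ is $C$-regular, and $e-\id=(\tilde{g}-g)\circ g^{-1}$. The first two derivatives of $g^{-1}$ are bounded by $C$, and the third by $C/\eps$. The chain rule therefore gives $|e-\id|_{\eps}\leq C|\tilde{g}-g|_{\eps}$. By Proposition \ref{identity},
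\[
P(\tilde{g},f)-P(g,f)=P(e,gf)-c(e,g).
\]
The first term on the right is at most $C|e-\id|_{\eps}$ in absolute value, by Theorem \ref{bound}. For the second we have $|c(e,g)|\leq\|u_{g}\|\,\|u_{e}'\|\leq C\|e''\|\leq C|e-\id|_{\eps}$.
\end{proof}

For the second argument we use the following notion of proximity.

\begin{defn}
We say that $e\in\Diff^{2}$ is \textbf{$(M,\eps)$-small} if it has a lift satisfying
\[
\|e-\id\|\leq M\eps^{2},\hspace{7mm}\|e'-1\|\leq M\eps.
\]
\end{defn}

For $\eps\leq1$, a product of two $(M,\eps)$-small diffeomorphisms is $(C,\eps)$-small. The conjugate $geg^{-1}$ of an $(M,\eps)$-small $e$ by an $M$-regular $g$ is also $(C,\eps)$-small. Indeed it moves points by at most $M^{2}\eps^{2}$, and its derivative at $g(x)$ is
\[
e'(x)\,\frac{g'(e(x))}{g'(x)},\hspace{7mm}\text{where}\hspace{3mm}\bigg|\frac{g'(e(x))}{g'(x)}-1\bigg|\leq M^{3}\eps^{2}.
\]
The next proof is an instance of Lehto's majorant principle \cite{lehto}.

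\begin{lemma}\label{majorant}
Let $f,\tilde{f}\in\Diff^{\infty}$, and suppose that $\tilde{f}f^{-1}$ is $(M,\eps)$-small, where $0<\eps\leq1$. Then
\[
|L_{\tilde{f}}'(x+iy)-L_{f}'(x+iy)|\leq\frac{C\eps}{y}\hspace{7mm}\text{for }y\geq2\eps.
\]
\end{lemma}

\begin{proof}
By \eqref{koebe}, we may assume that $\eps$ is smaller than any given constant depending on $M$. Let $e$ be the lift of $\tilde{f}f^{-1}$ appearing in the definition of smallness, choose lifts with $\tilde{f}=ef$, and put
\[
E(x+iy):=x+iy+\chi(y/\eps)\big(e(x)-x\big).
\]
The derivative of $E$ differs from the identity by at most $C\eps$, and $E$ preserves each horizontal line. Thus $E$ is a diffeomorphism of $\HB$ which equals $e$ on $\RB$ and the identity for $y\geq\eps$. Its Beltrami coefficient is bounded in absolute value by $k:=C\eps<1$.

Define $W:\CB\rightarrow\CB$ to be $\phi_{\tilde{f}}\circ E\circ\phi_{f}^{-1}$ on $\phi_{f}(\HB)$, and $\psi_{\tilde{f}}\circ\psi_{f}^{-1}$ on $\psi_{f}(\HB_{-})$. The welding equations show that the two definitions agree along the common boundary curve, so $W$ is a quasiconformal homeomorphism. Write its Beltrami coefficient as $k\mu$, where $\|\mu\|_{\infty}\leq1$. On the half-plane $D:=\{y>\eps\}$ we have $W\circ\phi_{f}=\phi_{\tilde{f}}$, and $\mu$ vanishes on $\phi_{f}(D)$.

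Let $W_{t}$ be the Ahlfors-Bers family associated to $\mu$. Then $W_{0}=\id$, and $W_{k}$ is the composite of $W$ with an affine map. The functions $\varphi_{t}:=W_{t}\circ\phi_{f}$ are univalent on $D$ and depend holomorphically on $t$. Fix $z=x+iy$ with $y\geq2\eps$. By Bieberbach's inequality, the holomorphic function
\[
t\mapsto\varphi_{t}''(z)/\varphi_{t}'(z),\hspace{7mm}|t|<1,
\]
is bounded by $4/(y-\eps)\leq8/y$. Its values at $t=0$ and $t=k$ are $L_{f}'(z)$ and $L_{\tilde{f}}'(z)$. By the Schwarz lemma they differ by at most $16k/y$.
\end{proof}

\begin{lemma}\label{second}
Let $f,\tilde{f}$ and $\eps$ be as in Lemma \ref{majorant}, and let $g\in\Diff^{\infty}$ be $M$-regular. Then
\[
|P(g,\tilde{f})-P(g,f)|\leq C\eps\,|g-\id|_{1}.
\]
\end{lemma}

\begin{proof}
We express both values of $P$ by \eqref{area}, using the extensions at scale 1. As in the proof of Theorem \ref{bound}, both integrands are bounded by $C|g-\id|_{1}$. The region $y\leq2M\eps$ therefore contributes at most $C\eps|g-\id|_{1}$ to the difference.

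In the remaining region, both $y$ and $\operatorname{Im}G$ are at least $2\eps$. The diffeomorphism $(g\tilde{f})(gf)^{-1}=g(\tilde{f}f^{-1})g^{-1}$ is $(C,\eps)$-small, so Lemma \ref{majorant} applies both to the pair $f,\tilde{f}$ and to the pair $gf,g\tilde{f}$. Replacing $f$ by $\tilde{f}$ thus changes each of $L_{f}'$, $L_{gf}'$ and $L_{gf}'\circ G$ by at most $C\eps/y$, while each of them is bounded by $C/y$. By Lemma \ref{extension}, the integrand changes by at most $C\eps|g-\id|_{1}$.
\end{proof}

We can now define approximate primitives on all of $\Diff^{2}$.

\begin{cons}\label{smoothing}
Fix a smooth function $\rho$, supported in $[-1,1]$, with
\[
\int\rho(x)\,dx=1,\hspace{7mm}\int x\rho(x)\,dx=\int x^{2}\rho(x)\,dx=0.
\]
For $g\in\Diff^{2}$, let $g_{\eps}$ be the convolution of a lift of $g$ with $\eps^{-1}\rho(\cdot/\eps)$. If $\omega_{g}$ denotes the modulus of continuity of $g''$, then Taylor's theorem gives
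\begin{equation}\label{mollify}
\|(g_{\eps}-g)^{(j)}\|\leq C_{\rho}\,\eps^{2-j}\omega_{g}(\eps)\quad(j=0,1,2),\hspace{7mm}\|g_{\eps}'''\|\leq C_{\rho}\,\eps^{-1}\omega_{g}(\eps).
\end{equation}
In particular $g_{\eps}$ defines an element of $\Diff^{\infty}$ for all sufficiently small $\eps$. For those $\eps$ for which it does not, we redefine $g_{\eps}:=\id$.

Next, for each $f\in\Diff^{2}$ and each $\eps$, choose $\hat{f}\in\Diff^{\infty}$ so close to $f$ that both $\hat{f}f^{-1}$ and its inverse are $(1,\eps)$-small. We suppress the dependence of $\hat{f}$ on $\eps$ from the notation, and define
\[
p_{\eps}(g,f):=\operatorname{Re}P(g_{\eps},\hat{f}),\hspace{7mm}f,g\in\Diff^{2}.
\]
\end{cons}

\begin{prop}\label{approx}
The functions $p_{\eps}$ have the following properties, where suprema are taken over $f\in\Diff^{2}$.
\begin{enumerate}
\item For each $g\in\Diff^{2}$ and each $\eps$, we have $\sup_{f}|p_{\eps}(g,f)|<\infty$.
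\item For all $g,h\in\Diff^{2}$,
\[
\lim_{\eps\rightarrow0}\;\sup_{f}\big|c(g,h)-p_{\eps}(h,f)-p_{\eps}(g,hf)+p_{\eps}(gh,f)\big|=0.
\]
\item If $g\in\Diff^{2+\alpha}$, then $\sup_{f}|p_{2^{-n}}(g,f)|$ is bounded independently of $n$.
\end{enumerate}
\end{prop}

\begin{proof}
The first property is immediate from Theorem \ref{bound}.

For the second, fix $g$ and $h$. In this proof all constants may depend on $g$ and $h$, but not on $f$ or $\eps$. By \eqref{mollify} there is an $M$ such that $g_{\eps}$, $h_{\eps}$, $g_{\eps}h_{\eps}$ and $(gh)_{\eps}$ are $M$-regular for all small $\eps$. Proposition \ref{identity} gives
\begin{equation}\label{exact}
c(g_{\eps},h_{\eps})=P(h_{\eps},\hat{f})+P(g_{\eps},h_{\eps}\hat{f})-P(g_{\eps}h_{\eps},\hat{f}).
\end{equation}
Since $g_{\eps}\rightarrow g$ and $h_{\eps}\rightarrow h$ in the $C^{2}$ topology, the left hand side tends to $c(g,h)$. The first term on the right has real part $p_{\eps}(h,f)$. We treat the other two terms in turn.

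For the middle term, observe that
\[
\widehat{hf}\circ(h_{\eps}\hat{f})^{-1}=\big(\widehat{hf}\,(hf)^{-1}\big)\circ\big(h\,(f\hat{f}^{-1})\,h^{-1}\big)\circ\big(hh_{\eps}^{-1}\big).
\]
The first factor is $(1,\eps)$-small by construction, and the second is the conjugate by $h$ of a $(1,\eps)$-small diffeomorphism. The third is $(C,\eps)$-small by \eqref{mollify}, because $hh_{\eps}^{-1}-\id=(h-h_{\eps})\circ h_{\eps}^{-1}$. The product is therefore $(C,\eps)$-small, and Lemma \ref{second} yields
\[
\big|P(g_{\eps},h_{\eps}\hat{f})-P(g_{\eps},\widehat{hf})\big|\leq C\eps\,|g_{\eps}-\id|_{1}\leq C\big(\eps+\omega_{g}(\eps)\big).
\]
This tends to zero.

For the last term, write
\[
g_{\eps}h_{\eps}-gh=(g_{\eps}-g)\circ h_{\eps}+(g\circ h_{\eps}-g\circ h).
\]
By \eqref{mollify} and the chain rule, the $j^{th}$ derivative of each summand is uniformly $o(\eps^{2-j})$ for $j=0,1,2$. Here we use the uniform continuity of $g''$ for the second summand when $j=2$. Moreover
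\[
(g_{\eps}h_{\eps})'''=(g_{\eps}'''\circ h_{\eps})(h_{\eps}')^{3}+3(g_{\eps}''\circ h_{\eps})h_{\eps}'h_{\eps}''+(g_{\eps}'\circ h_{\eps})h_{\eps}'''
\]
is uniformly $o(\eps^{-1})$. Comparing with \eqref{mollify} for $gh$, we conclude that $|g_{\eps}h_{\eps}-(gh)_{\eps}|_{\eps}\rightarrow0$. By Lemma \ref{first},
\[
\big|P(g_{\eps}h_{\eps},\hat{f})-P((gh)_{\eps},\hat{f})\big|\leq C\,|g_{\eps}h_{\eps}-(gh)_{\eps}|_{\eps}\rightarrow0.
\]
Both estimates are uniform in $f$, so taking real parts in \eqref{exact} proves the second property.

Finally, suppose that $\omega_{g}(\eps)\leq C\eps^{\alpha}$. Then \eqref{mollify} gives $|g_{\eps/2}-g_{\eps}|_{\eps}\leq C\eps^{\alpha}$. By Lemma \ref{first}, for all small $\eps$ we have
\[
|P(g_{\eps/2},f_{1})-P(g_{\eps},f_{1})|\leq C\eps^{\alpha}\hspace{7mm}\text{for all }f_{1}\in\Diff^{\infty}.
\]
These bounds are summable over $\eps=2^{-n}$. Together with Theorem \ref{bound} for finitely many initial values of $n$, they bound $P(g_{2^{-n}},f_{1})$ uniformly in $n$ and $f_{1}$. The third property follows.
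\end{proof}

The results stated in the introduction are now quickly deduced.

\begin{proof}[Proof of Theorem \ref{mainintro}]
Let $\Gamma\subset\Diff^{2}$ be amenable, and let $m$ be a left invariant mean on $\ell^{\infty}(\Gamma)$. By the first part of Proposition \ref{approx}, we may define
\[
b_{\eps}(g):=m\big(f\mapsto p_{\eps}(g,f)\big),\hspace{7mm}g\in\Gamma.
\]
By invariance, the mean of $f\mapsto p_{\eps}(g,hf)$ is also $b_{\eps}(g)$ for every $h\in\Gamma$. Applying $m$ to the second part of Proposition \ref{approx}, we find that
\[
c(g,h)=\lim_{\eps\rightarrow0}\delta b_{\eps}(g,h),\hspace{7mm}g,h\in\Gamma.
\]
A 2-cycle of $\Gamma$ is a finite sum of pairs $(g,h)$, and every coboundary vanishes on it. Hence $c$ vanishes on all 2-cycles. Since $H^{2}(\Gamma;\RB)=\operatorname{Hom}(H_{2}(\Gamma;\ZB),\RB)$, the restriction of $gv$ to $\Gamma$ is zero.

An amenable group preserves a probability measure on $\TB$, so the statement about foliated bundles follows from Proposition \ref{transfer}. If the holonomy does not preserve orientation, we first pass to a double cover. This is injective on real cohomology.
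\end{proof}

\begin{proof}[Proof of Theorem \ref{weakintro} and Corollary \ref{virintro}]
For $f,g\in\Diff^{2+\alpha}$, let $p(g,f)$ be the limit of the bounded sequence $p_{2^{-n}}(g,f)$ along a fixed nonprincipal ultrafilter. The second and third parts of Proposition \ref{approx} show that $p$ is a primitive of $c$ on $\Diff^{2+\alpha}$ which is bounded along orbits. Both results now follow from Lemma \ref{weak}.
\end{proof}

\begin{rmk}\label{pl}
The form $A$ extends to functions of bounded variation if one fills in the jumps of the plane curve $(a,b)$ by straight segments. The class $gv$ extends correspondingly to piecewise smooth homeomorphisms \cite{ghys,tsuboi}. It is well known that this extension is nonzero on some abelian groups. For example, let $g$ and $h$ be piecewise linear homeomorphisms supported on two arcs which meet in a single point, and suppose that each has one-sided slope 2 at that point. Then $g$ and $h$ commute, and
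\[
c(g,h)-c(h,g)=2A(u_{h},u_{g})=\pm(\log2)^{2}.
\]
Thus Theorem \ref{mainintro} becomes false if the logarithmic derivatives are only assumed to have bounded variation.
\end{rmk}

\begin{rmk}
Two questions are not answered here. First, we do not know whether $gv$ is weakly bounded on $\Diff^{2}$ itself, since the bound in the first part of Proposition \ref{approx} depends on $\eps$. Second, the welding construction uses the whole circle. It therefore does not decide whether $GV$ vanishes for an arbitrary real analytic codimension one foliation of a closed manifold with amenable fundamental group.
\end{rmk}

\end{document}
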